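\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}

\newtheorem{lemma}{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Strict convexity of the first passage percolation limit shape in every dimension --- a path entropy approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider i.i.d.\ first passage percolation on $\bZ^d$, $d\geq 2$, with edge weights that have a log-concave density, and prove that the limit shape is strictly convex. This includes exponential weights (the Eden and Richardson growth models), uniform weights, and Gamma weights of shape at least one. To our knowledge, strict convexity was previously known only for exponential weights in the plane. The main step is an entropy count. There are only polynomially many ways to join two geodesics at a point, and this forces the weights along a geodesic to fluctuate on a polynomial scale. A superadditive limit of exponential path costs therefore has a finite critical exponent, which we show is incompatible with a flat piece of the shape.
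\end{abstract}

\tableofcontents

\section{Introduction}

Much of the large-scale geometry of First Passage Percolation (FPP) is governed by its limit shape. The model is due to Hammersley and Welsh \cite{HW}, and the shape was shown to exist by Richardson \cite{Rich}, Cox and Durrett \cite{CD} and Kesten \cite{Kesten}. Subadditivity makes it convex, but says little more.

A long-standing conjecture is that the shape is \emph{strictly} convex when the edge weights are continuous; see \cite{ADH} for its history. Atoms can create flat edges, as Durrett and Liggett showed in \cite{DL}. Lalley \cite{Lalley} derives strict convexity from unproved hypotheses on fluctuations. In the plane, Damron and Hochman \cite{DH} construct non-polygonal shapes, and Dembin, Elboim and Peled \cite{DEP} rule out polygons with few sides for a class of continuous laws.

The best result we know of is the recent preprint \cite{OpenAI}, which proves strict convexity for exponential weights on $\bZ^2$, as well as differentiability for planar Gamma weights. For differentiability in planar last passage percolation see \cite{JRS}. We know of no i.i.d.\ law for which strict convexity has been proved in a dimension $d\geq 3$.

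Our aim is to prove the conjecture in all dimensions for all log-concave laws. We take our point of view from Gatea's work on grid entropy \cite{Gatea}, which builds on Bates \cite{Bates}. There, directed paths are counted through exponential costs whose superadditive limits determine a critical exponent, and the relative entropy of the weights along a path is bounded by the entropy of the number of available paths. We apply this bound to paths made of two geodesics. Their entropy is only logarithmic in their length, so the bound becomes very restrictive.

To state the results, give the nearest-neighbour edges of $\bZ^d$ i.i.d.\ weights $\tau_e\geq 0$. Let $T(\gamma)$ be the total weight of a path $\gamma$ and $T(x,y)$ the infimum over paths from $x$ to $y$. The time constant is
\[ \mu(x)=\lim_{n\to\infty}\frac{T(0,\lfloor nx\rfloor)}{n},\qquad x\in\bR^d, \]
and the limit shape is $\{x:\mu(x)\leq 1\}$.

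\begin{maintheorem}\label{A}
Let $d\geq 2$ and suppose that $\tau_e$ has a log-concave density on $[0,\infty)$.
\begin{enumerate}[label=(\roman*)]
\item The limit shape is strictly convex: its boundary contains no line segment.
\item Almost surely, the geodesic from $0$ to $z$ stays within distance $o(\mu(z))$ of the segment $[0,z]$ as $z\to\infty$.
\end{enumerate}
\end{maintheorem}

If we condition on a geodesic and on all the weights off it, the weights on it become the steps of a random walk, conditioned so that no stretch is slower than its best bypass. The entropy count enters through the following theorem about such walks.

Let $W_0=0,W_1,\ldots,W_N$ be a random walk with step density $f$, and let $c_{ab}\in(0,\infty]$ for $0\leq a<b\leq N$. Put
\[ Z=\bP(W_b-W_a\leq c_{ab}\ \text{for all } a<b), \]
and let $Q$ be the law of $W$ conditioned on this event. Define $Z_t(\lambda)$ and $Q_t^\lambda$ in the same way after adding $\lambda\in[0,\infty]$ to every $c_{ab}$ with $a<t<b$. Thus $Z_t(\infty)$ corresponds to cutting the walk at $t$.

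\begin{maintheorem}\label{B}
Let $f$ be log-concave and $B\geq 1$. There is $\epsilon\in(0,1)$ such that the following holds for all large $N$ and all $(c_{ab})$. If $Z\geq e^{-BN}$, and $Z_t(\infty)\leq N^BZ$ for all but $\epsilon N$ values of $t$, then $\operatorname{Var}_Q(W_s)>N^{2\epsilon}$ for some $s$.
\end{maintheorem}

Call a linear function $h$ \emph{supporting} if $h\leq\mu$ with equality at some nonzero point. For such $h$ define
\[ G_\theta(x)=\log \bE e^{-\theta(T(0,x)-h(x))},\qquad \Lambda(\theta)=\sup_{x\in\bZ^d\setminus\{0\}}\frac{G_\theta(x)}{\mu(x)}. \]
Theorem \ref{B} implies that $\Lambda$ has a finite critical exponent at zero.

\begin{maintheorem}\label{C}
Under the assumptions of Theorem \ref{A}, for every supporting $h$ there is $\alpha<\infty$ such that $\limsup_{\theta\downarrow 0}\theta^{-\alpha}\Lambda(\theta)=\infty$.
\end{maintheorem}

\begin{remark}
Several of our tools are borrowed. The skeletons and the convex hull argument of Section \ref{s4} follow Alexander \cite{Alex}, and record scales are used in FPP by Basu, Sidoravicius and Sly \cite{BSS}. The averaging of entropy over scales in Section \ref{s3} is in the spirit of Hochman and Shmerkin \cite{HS}. Other debts are noted where they occur. We use no result of \cite{OpenAI}.
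\end{remark}

Section \ref{s2} collects the inequalities we need. Section \ref{s3} proves Theorems \ref{B} and \ref{C}. In Section \ref{s4} we use Theorem \ref{C} to find scales at which passage times are controlled up to constant factors, and in Section \ref{s5} we deduce Theorem \ref{A}. We close with some open questions.

\section{Preliminaries}\label{s2}

\subsection{Passage Times and Exponential Costs}

Throughout, the weights have a log-concave density $f$, which is bounded and has an exponential tail. Paths are self-avoiding, and $|\gamma|$ is the number of edges of $\gamma$. Positive constants $c,C$ may change from line to line.

We use the following standard facts \cite{Kesten,ADH}. The function $\mu$ is a norm and $\mu(x)\leq \bE T(0,x)\leq C\mu(x)$. As $z\to\infty$, $T(0,z)/\mu(z)\to1$ a.s.\ and in $L^1$. Almost surely geodesics exist, and distinct paths with the same endpoints have distinct passage times.

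Fix a supporting $h$. For a path $\gamma$ from $x$ to $y$ write $S(\gamma)=T(\gamma)-h(y-x)$, and put
\[ S(x,y)=T(x,y)-h(y-x),\quad S(x)=S(0,x),\quad \phi(x)=\bE S(x),\quad g=\mu-h. \]
Then $S$ obeys the triangle inequality, $g$ is sublinear, and $\phi\geq g\geq 0$.

By Harris' inequality $G_\theta$ is superadditive, and by Jensen's inequality $G_\theta\geq-\theta\phi$. The function $\Lambda$ is convex with $0\leq\Lambda(\theta)\leq\theta$, so $\Lambda(\theta)/\theta$ is nondecreasing. Jensen's inequality also gives
\begin{equation}\label{neg}
\theta\,\bE S(x)_-\leq\log(1+e^{G_\theta(x)})\leq 1+\mu(x)\Lambda(\theta).
\end{equation}

\subsection{Log-Concave Measures}

Marginals of log-concave functions are log-concave \cite{Prek}. A real log-concave variable with standard deviation $\sigma>0$ has density at most $1/\sigma$ \cite[Lemma 5.5]{LV}; we call this the \emph{density bound}.

Write $\|X\|_{\exp}=\inf\{s>0:\bE e^{X_+/s}\leq2\}$. This is subadditive, and
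\[ \Big\|\max_{i\leq k}X_i\Big\|_{\exp}\leq C\log(2k)\max_{i\leq k}\|X_i\|_{\exp}. \]

\begin{lemma}\label{tail}
If $\bP(|S(x)|\geq s)\leq 1/4$, then $\|S(x)\|_{\exp}\leq Cs$. In particular $\|S(x)\|_{\exp}\leq C\,\bE|S(x)|$.
\end{lemma}

\begin{proof}
Passage times inside a finite box are concave functions of the weights, so their survival functions are log-concave. Letting the box grow, the same holds for $S(x)$. From $\bP(S(x)\geq -s)\geq 3/4$ and $\bP(S(x)\geq s)\leq1/4$ we get $\bP(S(x)\geq(2k+1)s)\leq 3^{-k}$.
\end{proof}

The next inequality interpolates between those of Pr\'ekopa--Leindler and Ahlswede--Daykin \cite{AD}. Versions of it appear in \cite{CM,HKS}.

\begin{lemma}\label{four}
Let $\varphi_1,\ldots,\varphi_N:\bR\to\bR$ be nondecreasing and $1$-Lipschitz. For $x,y\in\bR^N$ put $v_s=\varphi_s(y_s-x_s)$. If nonnegative Borel functions satisfy $F_1(x)F_2(y)\leq F_3(x+v)F_4(y-v)$ for all $x,y$, then
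\[ \int F_1\int F_2\leq\int F_3\int F_4. \]
\end{lemma}

\begin{proof}
Integrating out one coordinate at a time reduces the claim to $N=1$, and by truncation we may assume $0<\int F_1,\int F_2<\infty$. Let $x(u),y(u)$ be the quantile functions of the normalized $F_1,F_2$. Then $F_1(x)x'=\int F_1$ and $F_2(y)y'=\int F_2$ a.e. Put $X=x+v$ and $Y=y-v$. Over any interval, the increments of $X$ and $Y$ lie between those of $x$ and $y$ and have the same sum. So $X,Y$ are nondecreasing and $X'Y'\geq x'y'$ a.e. By Cauchy--Schwarz,
\[ \int F_3\int F_4\geq\Big(\int_0^1\sqrt{F_3(X)X'F_4(Y)Y'}\,du\Big)^2\geq\int F_1\int F_2.\qedhere \]
\end{proof}

\subsection{A Gaussian Coupling of the Edge Weights}

Write $\tau_e=\tau(\xi_e)$, where the labels $\xi_e$ are independent standard Gaussians and $\tau$ is increasing.

\begin{lemma}\label{semi}
The derivative $\tau'$ is locally Lipschitz, and $\tau''\leq C_0$ a.e.\ for some $C_0>0$.
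\end{lemma}

\begin{proof}
The first claim holds because $f$ is positive and locally Lipschitz in the interior of its support. Let $F$ and $\Phi$ be the distribution functions of $\tau_e$ and $\xi_e$. Both $\log F$ and $\log(1-F)$ are concave. So $\tau=H\circ R$, where $R=-\log(1-\Phi)$ and $H$ is concave and increasing. Hence $\tau''\leq H'(R)R''$. Recall that $R''=R'(R'-x)\in(0,1)$. For $x\geq0$ this gives $\tau''\leq H'(\log 2)$.

For $x<0$ it gives $\tau''\leq(1+|x|)\tau'$, where $\tau'(x)=(\log\Phi)'(x)/(\log F)'(\tau(x))$. The numerator is at most $1+|x|$. By concavity and $\tau\geq 0$, the denominator is at least $(\log\Phi(1)-\log\Phi(x))/\tau(1)\geq c(1+x^2)$.
\end{proof}

We use this to show that any tendency of a passage time to fall below its mean can be amplified. For convex functions of Gaussians, results of this kind are due to Paouris and Valettas \cite{PV} and Chen \cite{Chen}.

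\begin{lemma}\label{amp}
There is $\theta_0>0$ such that for $0<\theta\leq\theta_0$ and $x\in\bZ^d$,
\begin{equation}\label{ampeq}
G_\theta(x)\leq\tfrac18G_{4\theta}(x)-\tfrac12\theta\phi(x)
\end{equation}
and $G_\theta(x)+\theta\phi(x)\leq C\theta^{3/2}\mu(x)$. In particular $\Lambda(\theta)\leq C\theta^{3/2}$.
\end{lemma}

\begin{proof}
Let $F$ be the minimum of a constant and the passage time from $0$ to $x$ inside a finite box, viewed as a function of the labels. Using the minimizer at $\xi+u$ and Lemma \ref{semi},
\[ F(\xi)-F(\xi+2u)\geq 2\big(F(\xi)-F(\xi+u)\big)-C_0|u|^2. \]
Let $\psi(\theta)=\log\bE e^{-\theta(F-\bE F)}$. The Bou\'e--Dupuis formula \cite{BD} states that $\psi(\theta)=\sup_u[\theta a(u)-b(u)]$. Here $u$ ranges over square-integrable drifts progressively measurable for a Brownian motion $\beta$, and
\[ a(u)=\bE\Big[F(\beta_1)-F\Big(\beta_1+\int_0^1u_s\,ds\Big)\Big],\qquad b(u)=\frac12\bE\int_0^1|u_s|^2ds. \]
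We have $a(2u)\geq 2a(u)-2C_0b(u)$ and $b(2u)=4b(u)$. Hence $\psi(4\theta)\geq8\psi(\theta)$ for $\theta\leq\theta_0:=1/(2C_0)$.

Removing the truncations, the same holds for $\psi(\theta)=G_\theta(x)+\theta\phi(x)$, which is \eqref{ampeq}. For the second bound, iterate until the parameter lies in $(\theta_0,4\theta_0]$ and use $\psi(\theta)\leq\theta\,\bE T(0,x)$.
\end{proof}

\subsection{Cutting Paths into Pieces}

We use the van den Berg--Kesten inequality \cite{BK} in the following form.

\begin{lemma}\label{bk}
Let $a_1,\ldots,a_k$ be deterministic nonnegative functions on paths, and let $\theta>0$. Then
\[ \bE\sup_{\gamma^1,\ldots,\gamma^k\ \mathrm{edge\text{-}disjoint}}\ \prod_ia_i(\gamma^i)e^{-\theta T(\gamma^i)}\leq\prod_i\bE\sup_\gamma a_i(\gamma)e^{-\theta T(\gamma)}. \]
\end{lemma}

\begin{proof}
By monotone convergence we may assume each $a_i$ has finite support. One edge at a time, give each index $i$ its own independent copy of $\tau_e$. With everything else fixed, this replaces an expression $\max(A_0,\max_iA_ie^{-\theta\tau_e})$ by $\max(A_0,\max_iA_ie^{-\theta\tau_e^i})$. Keeping only the largest $A_i$ with $i\geq1$ shows that the expectation does not decrease. At the end the factors are independent, and we drop the disjointness.
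\end{proof}

\begin{lemma}\label{pieces}
There is $c_0>0$ with the following property. For each $\delta\in(0,1)$ there are a constant $C_\delta$ and an a.s.\ finite $\Xi_\delta$ such that, whenever a path $\gamma$ from $0$ is cut into consecutive pieces $\gamma^1,\ldots,\gamma^k$ with displacements $x_1,\ldots,x_k$,
\[ \sum_i\max\{(1-\delta)\mu(x_i),\,c_0|\gamma^i|\}\leq T(\gamma)+C_\delta k+\Xi_\delta. \]
\end{lemma}

\begin{proof}
A given path with $r$ edges has $T\leq 2c_0r$ with probability at most $(2ec_0\|f\|_\infty)^r$. Choose $c_0\leq1/2$ so that the union over all such paths from $0$ has probability at most $e^{-r}$. By Lemma \ref{amp}, choose $\theta\leq1$ with $\bE e^{-\theta T(0,x)}\leq e^{-\theta(1-\delta/2)\mu(x)}$ for all $x$. Writing $\kappa(\gamma^i)$ for the maximum in the statement,
\[ \sum_x\bE\sup_{\gamma:0\to x}e^{\theta(\kappa(\gamma)-T(\gamma))}\leq\sum_xe^{-\theta\delta\mu(x)/2}+\sum_r(2r+1)^d(e^{-\theta c_0r}+e^{-r/2})=:\Sigma<\infty. \]
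Let $e^{\theta C_\delta}=2\Sigma$. By Lemma \ref{bk}, the supremum of $\exp\theta(\sum_i\kappa(\gamma^i)-T(\gamma)-C_\delta k)$ over all paths and subdivisions has expectation at most $\sum_k2^{-k}$.
\end{proof}

\section{The Entropy of a Cut Geodesic}\label{s3}

\subsection{The Plan for Proving Theorem \ref{B}}

Suppose the conditioned walk has very small fluctuations. Then at most scales, neighbouring intervals have nearly the same empirical measure of centred heights. If we raise the heights to the left of $t$ by about $\lambda$, the location $t$ becomes visible at many scales. Few locations can be visible in one configuration, so the raised configuration is unlikely.

On the other hand, we can raise one sample at the expense of a second sample, whose constraints at $t$ must then be relaxed by $\lambda$. So relaxing the constraints must gain a lot of probability. Summed over dyadic $\lambda$, the gains exceed $N^B$.

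\subsection{Exchanging Heights Between Two Samples}

We identify configurations which differ by an additive constant. Fix $t$ and $\lambda\in(0,\infty)$. For two configurations $W,W'$ put
\[ \xi_s=(W'_s-W'_t)-(W_s-W_t). \]
Let $[x]_a^b$ be the point of $[a,b]$ nearest to $x$.

\begin{definition}
The \emph{lift} of $W$ towards $W'$ is $W+v$, where $v_s=[\xi_s]_0^\lambda$ for $s<t$ and $v_s=0$ for $s\geq t$.
\end{definition}

\begin{lemma}\label{exch}
Let $E,E',E''$ be Borel sets of configurations.
\begin{enumerate}[label=(\roman*)]
\item If the lift of every $W\in E$ towards every $W'\in E'$ lies in $E''$, then
\[ Q(E)\,Q_t^\lambda(E')\leq\frac{Z_t(2\lambda)}{Z_t(\lambda)}\,Q(E''). \]
\item If $E'$ contains $W+v$ whenever $W\in E$, $v_t=0$ and $\max_s|v_s|\leq\lambda$, then $Q_t^\lambda(E')\geq Q(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma \ref{four} in the coordinates $(W_s-W_t)_{s\neq t}$. Each $F_i$ is the density of the walk, multiplied by the indicator of a set of constraints and the indicator of an event. Suppose $W$ satisfies the original constraints and $W'$ satisfies those relaxed by $\lambda$. Put $X=W+v$ and $Y=W'-v$.

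(i) Take $v$ from the lift. If $a<b\leq t$ or $t\leq a<b$, then $v_b-v_a=\vartheta(\xi_b-\xi_a)$ for some $\vartheta\in[0,1]$. So $X_b-X_a$ and $Y_b-Y_a$ lie between $W_b-W_a$ and $W_b'-W_a'$ and have the same sum. These constraints are therefore preserved. Taking $b=a+1$, log-concavity shows that the product of the two densities does not decrease.

If $a<t<b$, then $X_b-X_a\leq c_{ab}$ and $Y_b-Y_a\leq c_{ab}+2\lambda$. Lemma \ref{four} gives
\[ ZQ(E)\cdot Z_t(\lambda)Q_t^\lambda(E')\leq ZQ(E'')\cdot Z_t(2\lambda). \]

(ii) Take $v_s=[\xi_s]_{-\lambda}^0$ for $s<t$ and $v_s=[\xi_s]_0^\lambda$ for $s\geq t$. Pairs on one side of $t$ behave as in (i). If $a<t<b$, then $v_a+\lambda=[\xi_a+\lambda]_0^\lambda$. So both $X_b-X_a-\lambda$ and $Y_b-Y_a$ lie between $W_b-W_a$ and $W_b'-W_a'-\lambda$, and hence are at most $c_{ab}$. Lemma \ref{four} gives $ZQ(E)\cdot Z_t(\lambda)\leq Z_t(\lambda)Q_t^\lambda(E')\cdot Z$.
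\end{proof}

\subsection{Fluctuations of the Conditioned Walk}

\begin{proof}[Proof of Theorem \ref{B}]
In this proof $c,C$ are absolute constants. Fix integers $M$ and $r$ with
\[ \log M\geq3200\log3,\qquad r>6400(B+1). \]
We then take $\delta$ small in terms of $r$, next $\epsilon$ small in terms of $M$ and $\delta$, and finally $N$ large. For any configuration put
\[ U_s=W_s-W_N-\bE_Q(W_s-W_N). \]
A lift changes $U$ to $U+v$. Suppose the conclusion fails. Then $\|U_s\|_2\leq2N^\epsilon$ for all $s$, where $\|\cdot\|_2$ is the norm of $L^2(Q)$. Note that $Q$ is log-concave.

Let $M^k\leq N<M^{k+1}$. A \emph{block} is an $M$-adic subinterval $I$ of $\{1,\ldots,M^k\}$ of length at least $M$. Its children are $I_1,\ldots,I_M$, from left to right. Each $t\leq M^k$ lies in $k$ blocks. A \emph{random block} equals $I$ with probability $|I|/(kM^k)$.

For an interval $J$, let $\nu_J$ be the empirical probability measure of the values $U_s$, $s\in J$, rounded down to multiples of $\omega=N^{-2\epsilon}$. A block $I$ is \emph{balanced} in a configuration if $\|\nu_{I_i}-\nu_I\|_{TV}\leq\delta$ for every $i$. Define the deterministic quantities
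\[ p_J(x)=\frac1{|J|^2}\sum_{s,s'\in J}Q(|U_s-U_{s'}|\leq x),\qquad V_I=\min\{x:p_I(x)\geq1/2\}. \]
By Markov's inequality $V_I\leq 8N^\epsilon$. Call $I$ \emph{regular} if $V_I>N^{-\epsilon}$ and $Q(I\text{ is balanced})\geq1-\delta$.

\textbf{Claim 1.} A random block is regular with probability at least $1/2$.

\emph{Proof of Claim 1.} By the chain rule, the Shannon entropy of $\nu_{\{1,\ldots,M^k\}}$ equals
\[ \sum_I\frac{|I|}{M^k}\cdot\frac1M\sum_iD_{KL}(\nu_{I_i}\|\nu_I). \]
An integer-valued variable $X$ has entropy at most $C+\log(1+\bE|X|)$. So the $Q$-mean of this sum is at most $4\epsilon\log N\leq8\epsilon k\log M$. By Pinsker's and Markov's inequalities, a random block has $Q(I\text{ is balanced})<1-\delta$ with probability at most $4\epsilon\delta^{-3}M\log M\leq1/4$.

Next let $w_s=W_s-W_{s-1}$, let $q$ be the $N^{-\epsilon/2}$-quantile of $f$, and let $n_0=\#\{s:w_s\leq q\}$. For the unconditioned walk $\bE N^{\epsilon n_0/2}\leq2^N$. By Jensen's inequality,
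\[ \tfrac\epsilon2\log N\cdot\bE_Qn_0\leq\log(2^N/Z), \]
so $\bE_Qn_0=o(N)$. Under $Q$, given the other steps, $w_s$ has density $f$ conditioned to lie below some threshold. If the threshold exceeds $q$, this density is at most $\|f\|_\infty N^{\epsilon/2}$. Hence for $s'<s$,
\[ Q(|U_s-U_{s'}|\leq N^{-\epsilon})\leq Q(w_s\leq q)+2\|f\|_\infty N^{-\epsilon/2}. \]
The diagonal $s=s'$ contributes at most $1/M$ to $p_I$. So a random block has $p_I(N^{-\epsilon})<1/2$ with probability $1-o(1)$. \hfill$\square$

Given a configuration and a block $I$, let $j$ be the largest index with $\|\nu_{I_j}-\nu_{I_M}\|_{TV}>2\delta$. We say that the points of $I_j\cup I_{j+1}$ are \emph{marked in $I$}. If there is no such $j$, nothing is marked in $I$.

\textbf{Claim 2.} Let $I$ be regular, $V=V_I$ and $2\leq i\leq M-1$. At least a tenth of the points $t\in I_i$ are \emph{useful for $I$}, in the following sense. There are events $E_I,E_I'$, depending on $t$, such that for every $\lambda$ with
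\begin{equation}\label{range}
2^{-r}V/320<\lambda\leq V/320
\end{equation}
we have $Q(E_I)\geq1/4$ and $Q_t^\lambda(E_I')\geq1/8$, and $t$ is marked in $I$ in the lift of any $W\in E_I$ towards any $W'\in E_I'$.

\emph{Proof of Claim 2.} Since $I$ is regular and $\omega=o(V)$, every child $J$ of $I$ satisfies
\[ p_J(2V)\geq p_I(V)-3\delta\geq0.4,\qquad p_J(V/2)\leq p_I(V/2+2\omega)+3\delta\leq0.6. \]
So there are $s_0\in I_{i-1}$ and a set $\Gamma$, containing at least a fifth of $I_{i-1}$, with $Q(|U_s-U_{s_0}|\leq2V)\geq0.2$ for all $s\in\Gamma$. The density bound gives $\|U_s-U_{s_0}\|_2\leq20V$ on $\Gamma$. Let $\bar U$ and $\varsigma$ be the empirical mean and standard deviation of $(U_s)_{s\in\Gamma}$. Then $\|\varsigma\|_2\leq40V$, so $Q(\varsigma>160V)\leq1/16$.

At least a tenth of the $t\in I_i$ have $\|\bar U-U_t\|_2>V/20$. Otherwise Chebyshev's inequality would give $p_{I_i}(V/2)\geq0.81\cdot0.96>0.6$. Fix such a $t$, and let $m$ be the $Q$-median of $\bar U-U_t$. Define
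\begin{align*}
E_I&=\{\bar U-U_t\leq m,\ \varsigma\leq160V,\ I\text{ is balanced}\},\\
E_I'&=\{\bar U-U_t\geq m+V/160,\ \varsigma\leq161V\}.
\end{align*}
Then $Q(E_I)\geq1/4$. By the density bound, the event $\{\bar U-U_t\geq m+V/80,\ \varsigma\leq160V\}$ has $Q$-probability at least $1/4-1/16$. Lemma \ref{exch}(ii) gives $Q_t^\lambda(E_I')\geq1/8$.

Let $W\in E_I$ and $W'\in E_I'$. The numbers $(\xi_s)_{s\in\Gamma}$ have mean at least $V/160$ and standard deviation at most $321V$. By Cantelli's inequality, a proportion $c$ of them are at least $V/320$. By Chebyshev's inequality, after decreasing $c$, a proportion $c$ of the $s\in I_{i-1}$ satisfy both $v_s=\lambda$ and $|U_s-\bar U|\leq CV$. Here $U$ refers to $W$.

Test $\nu_{I_{i-1}}$ against the function which rises linearly from $0$ to $1$ on the interval $[\bar U-(C+1)V,\bar U+(C+1)V]$ and is constant on either side. Since $v\geq0$, the lift increases the integral by at least $c(\lambda-\omega)/V\geq c2^{-r}>4\delta$. The lift does not change $\nu_{I_j}$ for $j>i$. As $I$ was balanced, after the lift the largest $j$ with $\|\nu_{I_j}-\nu_{I_M}\|_{TV}>2\delta$ is $i-1$ or $i$. So $t$ is marked. \hfill$\square$

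We now add up the gains. Let $\lambda$ be an integer power of $2$. Let $\mathcal B_\lambda(t)$ be the set of regular blocks $I\ni t$ for which \eqref{range} holds, and $\mathcal U_\lambda(t)$ the subset for which $t$ is useful. For $\mathcal I\subseteq\mathcal U_\lambda(t)$, Lemma \ref{exch}(i) gives
\[ Q\Big(\bigcap_{I\in\mathcal I}E_I\Big)\,Q_t^\lambda\Big(\bigcap_{I\in\mathcal I}E_I'\Big)\leq\frac{Z_t(2\lambda)}{Z_t(\lambda)}\,Q(t\text{ is marked in every }I\in\mathcal I). \]
Multiply by $(M-1)^{|\mathcal I|}$ and sum over $\mathcal I$. The left side becomes the $Q\otimes Q_t^\lambda$-mean of $M^{\#\{I:\,W\in E_I,\,W'\in E_I'\}}$. Let $n_\lambda(t)$ be the number of blocks of $\mathcal B_\lambda(t)$ in which $t$ is marked. By Jensen's inequality,
\[ M^{|\mathcal U_\lambda(t)|/32}\leq\frac{Z_t(2\lambda)}{Z_t(\lambda)}\,3^{|\mathcal B_\lambda(t)|}\,\Theta_\lambda(t),\qquad\Theta_\lambda(t):=\bE_Q\big[3^{-|\mathcal B_\lambda(t)|}M^{n_\lambda(t)}\big]. \]
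At most two children of a block are marked, so the average of $M^{\mathbf 1\{\text{marked}\}}$ over its children is at most $3$. Averaging over the $M$-adic digits of $t$, from the finest to the coarsest, shows that $\Theta_\lambda$ has average at most $1$ over $t\leq M^k$.

Take logarithms, use $\log\Theta\leq\Theta$, and sum over those $\lambda$ which satisfy \eqref{range} for some regular block. There are at most $\log N$ of them, and each regular block is counted for exactly $r$ of them. Since $Z_t(\cdot)$ is nondecreasing, we get
\[ \frac{r\log M}{32}\,u(t)\leq\log\frac{Z_t(\infty)}Z+rk\log3+\sum_\lambda\Theta_\lambda(t), \]
where $u(t)\leq k$ is the number of blocks for which $t$ is useful.

By the two claims, $u$ has average at least $k/25$. The exceptional $t$ in the hypothesis make up a proportion at most $M\epsilon\leq1/50$ of $\{1,\ldots,M^k\}$. Summing over the others and dividing by $M^k$,
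\[ \frac{rk\log M}{1600}\leq(B+1)\log N+rk\log3. \]
Since $\log N\leq2k\log M$, this gives $r\leq6400(B+1)$, a contradiction.
\end{proof}

\subsection{The Critical Exponent is Finite}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose instead that $\Lambda(\theta)=O(\theta^\alpha)$ for every $\alpha$. Let $B=d+2+2\log(2d)$ and take $\epsilon$ from Theorem \ref{B}. Let $n$ be large and $\theta=n^{-\epsilon/2}$. Then $\Lambda(4\theta)\leq n^{-2}$, so by \eqref{ampeq},
\begin{equation}\label{flat}
G_\theta(x)\leq1-\theta\phi(x)/2\quad\text{when }\mu(x)\leq n^2.
\end{equation}

We claim that $\sum_{\|x\|_1=n}e^{G_\theta(x)}\geq1/4$. If not, Lemma \ref{bk} and Borel--Cantelli show that a.s., for all large $k$, every path from $0$ made of $k$ pieces of $\ell^1$-displacement $n$ has $\theta S\geq k\log2$. Then $S(z)$ grows linearly in all directions, which is impossible as $h$ is supporting.

By \eqref{flat} we can therefore fix $z$ with $\|z\|_1=n$ and $\phi(z)\leq C\theta^{-1}\log n$. Let $\pi=(\pi_0,\ldots,\pi_N)$ be the geodesic from $0$ to $z$. By \eqref{neg}, \eqref{flat}, Markov's inequality and Lemma \ref{pieces}, there is $C_1$ such that with probability tending to one we have $N\leq C_1n$, $S(z)\leq n^{2\epsilon/3}$, and
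\[ S(0,x),\ S(x,z)\geq-n^{2\epsilon/3}\quad\text{for all }\|x\|_1\leq C_1n. \]
Since $S(z)=S(0,\pi_s)+S(\pi_s,z)$, on this event
\begin{equation}\label{tight}
|T(0,\pi_s)-h(\pi_s)|\leq2n^{2\epsilon/3}\quad\text{for all }s.
\end{equation}

For a path $\gamma$ from $0$ to $z$, let $W_s$ be the weight of its first $s$ edges. Let $c_{ab}$ be the passage time from $\gamma_a$ to $\gamma_b$ using no edge of $\gamma$. Then $\gamma$ is a geodesic exactly when $W_b-W_a\leq c_{ab}$ for all $a<b$. Indeed, any competitor splits into edges of $\gamma$ and excursions between vertices of $\gamma$, and under these constraints each part costs at least the corresponding increment of $W$.

So given $\pi$ and the weights off $\pi$, the law of $W$ is $Q$. We check that the hypotheses of Theorem \ref{B} hold with probability tending to one.

\emph{The lower bound on $Z$.} For each $\gamma$, $Z$ is the conditional probability of $\{\pi=\gamma\}$ given the weights off $\gamma$. So $\bE[\mathbf 1_{\pi=\gamma}/Z]\leq1$. Summing over paths gives $\bP(Z<(4d)^{-N})\leq\sum_{j\geq n}2^{-j}$.

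\emph{Most indices separate.} Let $m=\lceil\log n\rceil$. Say that $t\in[m,|\gamma|-m]$ \emph{separates} $\gamma$ if $h(\gamma_s)<h(\gamma_t)$ for all $s\leq t-m$ and $h(\gamma_s)>h(\gamma_t)$ for all $s\geq t+m$.

Suppose $n'$ indices in $[m,N-m]$ do not separate $\pi$. Each is an endpoint of an interval $[a,b]$ with $b-a\geq m$ and $h(\pi_b)\leq h(\pi_a)$. By Vitali's covering lemma, some disjoint family of these intervals has total length at least $n'/6$. Cut $\pi$ at their endpoints. The remaining pieces have total $h$-displacement at least $h(z)$, so Lemma \ref{pieces} gives
\[ (1-\delta)h(z)+c_0n'/6\leq h(z)+S(z)+C_\delta(2N/m+1)+\Xi_\delta. \]
As $\delta$ is arbitrary, $n'/n\to0$ in probability.

\emph{Counting cut geodesics.} Fix the weights. Consider pairs $(\gamma,t)$ such that $\gamma$ runs from $0$ to $z$, $|\gamma|\leq C_1n$, $t$ separates $\gamma$, and all constraints hold except possibly those with $a<t<b$. There are at most $(Cn)^d(2d)^{2m}\leq n^{B-1}$ choices for the middle piece $(\gamma_{t-m},\ldots,\gamma_{t+m})$.

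The middle piece a.s.\ determines the pair. To see this, take any path from $0$ to $\gamma_{t-m}$ which lies in $\{h<h(\gamma_t)\}$ and uses no edge of the middle piece. It uses no edge of $\gamma$ after $\gamma_{t-m}$. By the constraints with $b\leq t$, it is no faster than $(\gamma_0,\ldots,\gamma_{t-m})$. So the initial piece is the unique fastest such path, and the same argument applies to the final piece.

For fixed $(\gamma,t)$, the mean $\bE[\mathbf 1_{\pi=\gamma}Z_t(\infty)/Z]$ is at most $\bE Z_t(\infty)$, the probability that $\gamma$ satisfies the constraints just described. Therefore
\[ \bE\Big[\mathbf 1_{N\leq C_1n}\sum_{t\text{ separates }\pi}\frac{Z_t(\infty)}Z\Big]\leq n^{B-1}. \]
Since $N\geq n$, with probability tending to one $Z_t(\infty)\leq N^BZ$ for all separating $t$.

Theorem \ref{B} now gives $\max_s\operatorname{Var}_Q(W_s)>n^{2\epsilon}$ with probability tending to one. But also with probability tending to one, \eqref{tight} has $Q$-probability at least $1/2$. The density bound then gives $\operatorname{Var}_Q(W_s)\leq64n^{4\epsilon/3}$ for all $s$, a contradiction.
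\end{proof}

\section{Passage Times at a Record Scale}\label{s4}

\subsection{Record Scales and Directed Norms}

Take $\alpha\geq2$ as in Theorem \ref{C} and put $\chi=1/\alpha$. Maximizing $\theta^{-\alpha}\Lambda(\theta)$ over $[1/j,\infty)$ for $j=1,2,\ldots$ gives a sequence $\theta_*\to0$ such that
\[ a:=\Lambda(\theta_*)^\chi/\theta_*\to\infty,\qquad\Lambda(\theta)\leq(a\theta)^\alpha\quad\text{for }\theta\geq\theta_*. \]
Define $\ell=1/\Lambda(\theta_*)$, $\Delta_L=aL^\chi$ and $\Delta=\Delta_\ell=1/\theta_*$. Then
\begin{equation}\label{record}
\Lambda(1/\Delta)=1/\ell,\qquad\Lambda(t/\Delta_L)\leq t^\alpha/L\quad\text{for }t\geq1,\ L\leq\ell.
\end{equation}
By Lemma \ref{amp}, $\Delta=o(\ell)$. From now on all statements are meant for sufficiently large $\ell$ in this sequence. Constants may depend on $d,f,h,\alpha$, but never on $\ell$.

Let $A,m\geq1$ be constants, to be fixed in Lemma \ref{good}. Until then $c,C$ do not depend on them. Put $H_L=m\Delta_L$ and
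\[ \|x\|_L=\frac{\mu(x)}L+\frac{g(x)}{H_L},\qquad|x|_L=\min\{\|x'\|_L+\|x''\|_L:x=x'-x''\}. \]
The first is sublinear but not symmetric. The second is a norm, and $\mu(x)/L\leq|x|_L\leq\|x\|_L$. For $K\geq1$,
\begin{equation}\label{scale}
K^\chi|x|_L\leq|x|_{L/K}\leq K|x|_L,
\end{equation}
and the same holds for $\|\cdot\|_L$.

A convex body $\mathcal C$ with centroid $o$ satisfies $-(\mathcal C-o)\subseteq d(\mathcal C-o)$. Apply this to the unit ball of $\|\cdot\|_L$ and put $c_L=(d+1)o$. Then $\|c_L-y\|_L\leq d$ whenever $\|y\|_L\leq1$. Hence
\begin{equation}\label{centre}
\|c_L\|_L\leq d,\qquad\|c_L+x\|_L\leq d+1\quad\text{when }|x|_L\leq1.
\end{equation}

A \emph{scale} is a number $L=2^{-j}\ell\geq L_0$ with $j\geq0$ an integer. The constant $L_0\geq1$ is chosen so that $\|u\|_L\leq1/100$ for all scales $L$ and all $u\in[-2,2]^d$. This makes rounding to the lattice harmless.

\begin{definition}
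A scale $L$ is \emph{good} if $\phi(y)\leq AH_L$ for all $y\in\bZ^d$ with $|y-c_L|_L\leq1/2$.
\end{definition}

If $L$ is good and $s\geq1$ is an integer, splitting $y$ into $s$ nearly equal lattice vectors shows that
\begin{equation}\label{multiple}
\phi(y)\leq sAH_L\quad\text{when }|y-sc_L|_L\leq s/4.
\end{equation}

\subsection{Cells and Skeletons}

For $p,q\in\bZ^d$ define the cell-to-cell cost
\[ Y_L(p,q)=\min\{S(x,y):x,y\in\bZ^d,\ |x-p|_L\leq2,\ |y-q|_L\leq2\}. \]

\begin{lemma}\label{chain}
Let $L$ be a scale, and suppose all scales up to $L$ are good. There is $b\in\bZ^d$ with $\|b\|_L\leq C$ such that for all $p,q$,
\[ \|S(p-b,q+b)-Y_L(p,q)\|_{\exp}\leq CAH_L. \]
Consequently, for $\theta\leq c/(AH_L)$,
\begin{equation}\label{cell}
\bE e^{-\theta Y_L(p,q)}\leq2\exp\big(\tfrac12G_{2\theta}(q-p+2b)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $b_L=0$ at the smallest scale and $b_L=b_{L/2}+\lfloor12c_L\rfloor$ otherwise. By \eqref{scale}, $\|b_L\|_L\leq C$. Put $O_L(p)=\max_{|y-p|_L\leq2}S(y,p+b_L)$.

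By \eqref{scale} and a volume bound, the lattice points of $\{|y|_L\leq2\}$ are covered by $|\cdot|_{L/2}$-balls of radius $2$ centred at no more than $5^d$ of these points. With $u$ ranging over the centres,
\[ O_L(0)\leq\max_u\big[O_{L/2}(u)+S(u+b_{L/2},b_L)\big]. \]
The last displacement is within distance $3$ of $12c_L$ in $|\cdot|_L$. By \eqref{multiple}, \eqref{neg}, \eqref{record} and Lemma \ref{tail}, its cost has $\|\cdot\|_{\exp}\leq CAH_L$. At the smallest scale $O_L$ involves only bounded distances. Iterating,
\[ \|O_L(0)\|_{\exp}\leq\sum_{j\geq0}C(j+1)AH_{2^{-j}L}\leq CAH_L. \]
Take $b=b_L$. By reflecting the lattice and reversing paths, $\max_{|x|_L\leq2}S(-b,x)$ has the same law as $O_L(0)$. The triangle inequality gives the first claim, and Cauchy--Schwarz gives \eqref{cell}.
\end{proof}

The \emph{$L$-skeleton} of a path from $0$ is defined by $z_0=0$, with $z_i$ the first vertex after $z_{i-1}$ such that $|z_i-z_{i-1}|_L\geq1$. We call these pieces \emph{complete}. If there is no such vertex, the path ends with an incomplete piece.

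\begin{lemma}\label{skel}
There is $K_0(A)$ such that the following holds for every power of two $K\geq K_0(A)$. Let $L$ be a scale with $H_L\leq L$, and suppose all scales up to $L/K$ are good. Put $\theta=K^{\chi/2}/H_L$, and suppose
\begin{equation}\label{small}
G_{8\theta}(y)\leq1\quad\text{whenever }|y|_L\leq2.
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item For every $z\in\bZ^d\setminus\{0\}$ there are $y_1,\ldots,y_N\in\bZ^d$ with $|y_i|_L\leq2$ and
\[ \Big|\sum_iy_i-z\Big|_L\leq CNK^{-\chi},\qquad N+\sum_i\frac{\phi(y_i)}{H_L}\leq C\Big(1+\frac{\mu(z)}L+\frac{\phi(z)}{H_L}\Big). \]
\item $\Lambda(\theta)\leq C(\log K)/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H_L\leq L$ forces $L\geq a$, the number $L'=L/K$ is a scale. Take $b$ from Lemma \ref{chain} at scale $L'$. Fix a maximal subset of $\bZ^d$ containing $0$ whose points are at mutual $|\cdot|_{L'}$-distance greater than $1$.

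Given a path from $0$ to $z$ with $L$-skeleton $z_0,\ldots,z_N=z$, let $p_0=0$ and $p_N=z$. For the other $i$, let $p_i$ be a point of this net within distance $1$ of $z_i$. Then $|p_i-p_{i-1}|_{L'}\leq2K+2$, so there are at most $(9K)^d$ choices of $p_i$ given $p_{i-1}$. Put $y_i=p_i-p_{i-1}+2b$. For large $K$ we have $|y_i|_L\leq2$ for all $i$ and $|y_i|_L\geq1/2$ for $i<N$. Also $\sum y_i=z+2Nb$, which gives the first bound in (i).

For large $K$, \eqref{cell} applies at scale $L'$. By Lemma \ref{bk}, \eqref{ampeq} and \eqref{small},
\[ e^{G_\theta(z)}\leq\sum_{N\geq1}\sum_{(p_i)}\prod_{i=1}^N3e^{-\theta\phi(y_i)/2}. \]
So some sequence satisfies $G_\theta(z)\leq CN\log K-\frac\theta2\sum\phi(y_i)$. With $\Sigma=\sum\phi(y_i)/H_L$ and $\eta=CK^{-\chi/2}\log K$, this reads
\[ \Sigma\leq-2K^{-\chi/2}G_\theta(z)+\eta N. \]

To bound $N$, note that $H_L\leq L$ gives $|y|_L\leq h(y)/L+2\phi(y)/H_L$. Since $\mu(b)\leq CL/K$, summing over $i$ gives
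\[ (N-1)/2\leq\mu(z)/L+CN/K+2\Sigma. \]
For large $K$ we get $N\leq2+4\mu(z)/L+8\Sigma$ and $\eta\leq1/16$. Therefore
\[ 0\leq\Sigma\leq-4K^{-\chi/2}G_\theta(z)+8\eta(1+\mu(z)/L). \]
Part (i) follows from $-G_\theta\leq\theta\phi$. We also get $G_\theta(z)\leq C(1+\mu(z)/L)\log K$, and superadditivity of $G_\theta$ gives (ii).
\end{proof}

\subsection{Means and Fast Crossings}

\begin{lemma}\label{good}
The constants $A$ and $m$ can be chosen so that every scale is good.
\end{lemma}

\begin{proof}
Let $s=4(2d+3)$ and fix a power of two $K_1$ with $sdK_1^{-\chi}\leq1/2$. We take $A$ large in terms of $K_1$, then a power of two $K\geq K_0(A)$ large in terms of $K_1$, and finally $m=16K^{\chi/2}$.

Suppose all scales below $L^*$ are good. Let $y\in\bZ^d$ satisfy $|y-c_{L^*}|_{L^*}\leq1/2$, and put $L=L^*/K_1$. If $L<H_L$, then
\[ \phi(y)\leq C\mu(y)\leq CK_1L\leq AH_{L^*}. \]
Otherwise $L\geq a$ is a good scale. Since $\Lambda(\theta)/\theta$ is nondecreasing, \eqref{record} gives $\Lambda(1/(2\Delta_L))\leq1/(2L)$. By our choice of $m$, this implies \eqref{small}.

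Let $x=y-sc_L$. By \eqref{scale} and \eqref{centre}, $\|x\|_{L^*}\leq d+1$, so $\|x\|_L\leq CK_1$. Apply Lemma \ref{skel}(i) to $z=\lfloor nx\rfloor$ with $n$ large, recalling that $\phi(z)=ng(x)+o(n)$. With weights $\beta_i=1/n$ we obtain
\[ \Big|\sum_i\beta_iy_i-x\Big|_L\leq1,\qquad\sum_i\beta_i\phi(y_i)\leq CK_1H_L. \]
By Carath\'eodory's theorem for cones in $\bR^{d+1}$, we may change the $\beta_i\geq0$, keeping both sums, so that at most $d+1$ are nonzero. The remainder $w=y-\sum\lfloor\beta_i\rfloor y_i$ then has $|w-sc_L|_L\leq2d+3=s/4$. By subadditivity and \eqref{multiple},
\[ \phi(y)\leq CK_1H_L+sAH_L\leq(CK_1+A/2)H_{L^*}\leq AH_{L^*}.\qedhere \]
\end{proof}

We now fix $A$ and $m$ and absorb them into the constants.

\begin{lemma}\label{fast}
There is $x\in\bZ^d$ with $\bE S(x)_+^2\leq C\Delta^2$ such that, with probability at least $c$, some path $\gamma$ from $0$ to $x$ has $|\gamma|\leq C\ell$ and $S(\gamma)\leq-c\Delta$.
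\end{lemma}

\begin{proof}
Let $\theta=K^{\chi/2}/(m\Delta)$ with $K$ a large constant power of two. By \eqref{record} and convexity, $\Lambda(\theta)\geq K^{\chi/2}/(m\ell)$. This contradicts the conclusion of Lemma \ref{skel}(ii) at $L=\ell$, so \eqref{small} fails. Thus some $x$ with $\mu(x)\leq2\ell$ has $G_{8\theta}(x)>1$.

By \eqref{record}, $G_{16\theta}(x)$ and $G_{32\theta}(x)$ are at most $C$. The Paley--Zygmund inequality gives $\bP(e^{-8\theta S(x)}\geq e/2)\geq c$, that is, $\bP(S(x)\leq-c\Delta)\geq c$. On this event $T(0,x)\leq2\ell$. By Lemma \ref{pieces}, the geodesic then has at most $C\ell$ edges, outside an event of probability $o(1)$.

Finally \eqref{ampeq} gives $\phi(x)\leq C\Delta$. The moment bound follows from \eqref{neg} and Lemma \ref{tail}.
\end{proof}

\section{Application: The Limit Shape}\label{s5}

Suppose the boundary of the limit shape contains a segment. Let $h$ be a supporting functional at its midpoint. The face $\{x:h(x)=\mu(x)=1\}$ is then a compact convex set with more than one point. Let $v$ be an extreme point of this face, hence of the limit shape, and let $v'\neq v$ be another point of the face. We measure distance from the line through $v$ by the seminorm
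\[ \rho(x)=\min_{s\in\bR}\mu(x-sv), \]
so that $\rho(v')>0$.

Geodesics in direction $v$ stay in thin tubes. Since $g(v')=0$, our cells are wide in direction $v'$, so many disjoint tubes join the same two cells. We use this to find a displacement which costs almost nothing. Such displacements let us search for a fast crossing, and so beat the time constant.

\subsection{A Flat Piece Gives a Free Displacement}

\begin{lemma}\label{extreme}
For every $\delta>0$ there is $R\geq1$ such that, whenever $x_1+\cdots+x_k=nv$ with $n>0$,
\[ \sum_i\rho(x_i)\leq\delta n+R\Big(\sum_i\mu(x_i)-n\Big). \]
\end{lemma}

\begin{proof}
Take $n=1$, and suppose there are counterexamples with $R\to\infty$. Since $\rho\leq\mu$, they satisfy $\sum\mu(x_i)\to1$ and $\sum\rho(x_i)\geq\delta$. A subsequence of the measures $\sum\mu(x_i)\delta_{x_i/\mu(x_i)}$ converges to a probability measure on $\{\mu=1\}$ with barycentre $v$, under which $\rho$ has mean at least $\delta$. This is impossible because $v$ is extreme.
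\end{proof}

\begin{lemma}\label{free}
For each small $\epsilon>0$ and all large $\ell$ in our sequence, there is $y\in\bZ^d$ with $\mu(y)\geq\ell/4$ and $\bE S(y)_+\leq C\epsilon\Delta$. The constant $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
We choose a large power of two $K$, then a small $\kappa>0$, then a small $\eta\in(0,1)$, all independent of $\ell$. Put $L'=\ell/K$ and $\theta=K^{\chi/2}/\Delta$. Take $b$ from Lemma \ref{chain} at scale $L'$, so that $|2b|_\ell\leq1/4$ for large $K$. Define the norm
\[ |x|_*=\max\{|x|_{L'},\ \rho(x)/(\eta\ell)\}. \]

Call a path $\gamma$ \emph{thin} if $\rho(\gamma_s-\gamma_0)\leq\eta\ell$ for all $s$. Call a pair $p,q\in\bZ^d$ \emph{admissible} if $3/4\leq|q-p|_\ell\leq3/2$. Let $Y^*(p,q)$ be the infimum of $S$ over thin paths from $\{|x-p|_*\leq1\}$ to $\{|x-q|_*\leq1\}$. By \eqref{cell} and \eqref{record}, there is $B_K\geq1$, independent of $\eta$, such that for all admissible pairs
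\[ \bE e^{-2\theta Y^*(p,q)}\leq\bE e^{-2\theta Y_{L'}(p,q)}\leq B_K. \]
Choose $K$ and then $\kappa$ so that
\begin{equation}\label{choice}
(9K)^d\big(e^{-\epsilon K^{\chi/2}}+\sqrt{\kappa B_K}\big)\leq1/8.
\end{equation}

\textbf{Claim.} For each fixed $\eta$ and all large $\ell$, some admissible pair has $\bP(Y^*(p,q)\leq\epsilon\Delta)>\kappa$.

\emph{Proof of Claim.} Suppose not. Then $\bE e^{-\theta Y^*(p,q)}\leq e^{-\epsilon K^{\chi/2}}+\sqrt{\kappa B_K}$ for all admissible pairs.

Round the points of $\ell$-skeletons to a maximal subset of $\bZ^d$ containing $0$ with mutual $|\cdot|_*$-distances greater than $1$. A complete piece yields an admissible pair $p,q$. Given $p$, there are at most $(9K/\eta)^d$ choices of $q$. If the piece is thin then $\rho(q-p)\leq3\eta\ell$, and there are at most $(9K)^d$ choices.

Give each piece $\gamma$ the weight $e^{-\theta S(\gamma)}$, multiplied by $\zeta=(9K/\eta)^{-d}/(8B_K)$ if it is not thin. By \eqref{choice}, the expected maximal weight of a piece from $p$ to $q$, summed over $q$, is at most $1/4$. Lemma \ref{bk} and Borel--Cantelli now give the following. Almost surely, for all large $N$, every path $\gamma$ from $0$ made of $N$ complete pieces, $N'$ of which are not thin, satisfies
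\[ \theta S(\gamma)+N'\log(1/\zeta)\geq N\log2. \]

Apply this to the complete pieces of the geodesic from $0$ to $\lfloor nv\rfloor$, with $\ell$ fixed and $n\to\infty$. There are $N\geq n/(3\ell)$ of them, and their total cost is at most $S(\lfloor nv\rfloor)+2\ell=o(n)$. So $N'\geq c_1N$, where $c_1>0$ depends on $\zeta$ but not on $\ell$.

Cut each of these $N'$ pieces at a vertex which shows it is not thin. The geodesic now has at most $2N+1$ pieces, whose displacements $x_i$ satisfy $\sum\rho(x_i)\geq c_1\eta\ell N$. Let $\delta=\min(1,c_1\eta/12)$ and take $R$ from Lemma \ref{extreme}. Lemma \ref{pieces}, with parameter $\delta/(2R)$, gives
\[ \sum_i\mu(x_i)\leq(1+\delta/R)n+C'N+o(n), \]
with $C'$ independent of $\ell$. Append the bounded vector $nv-\lfloor nv\rfloor$ and apply Lemma \ref{extreme}. We get
\[ c_1\eta\ell N\leq2\delta n+RC'N+o(n)\leq\tfrac12c_1\eta\ell N+RC'N+o(N). \]
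This is false when $\ell$ is large. \hfill$\square$

Take the pair from the claim. The variable $Y^*(p,q)$ depends only on edges in the tube $\{x:\rho(x-p)\leq2\eta\ell\}$. Choose $J$ with $(1-\kappa)^J\leq\epsilon^2$ and put
\[ u_j=\lfloor5j\eta\ell\,v'/\rho(v')\rfloor,\qquad0\leq j<J. \]
The translates of the tube by the $u_j$ are disjoint, so the variables $Y^*(p+u_j,q+u_j)$ are i.i.d. Because $g(v')=0$,
\[ |u_j|_{L'}\leq5J\eta K/\rho(v')+1/100. \]
Neither $J$ nor $K$ depends on $\eta$, so we may fix $\eta$ to make this at most $1$. Then each of these variables is at least $Y_{L'}(p,q)$, and so $\bP(Y_{L'}(p,q)>\epsilon\Delta)\leq\epsilon^2$.

Let $y=q-p+2b$, so that $1/2\leq|y|_\ell\leq2$. By Lemma \ref{chain}, for $K$ large,
\[ \bP(S(y)>2\epsilon\Delta)\leq\epsilon^2+2e^{-c\epsilon K^\chi}\leq2\epsilon^2. \]
By \eqref{neg}, $\bE S(y)_-\leq3\Delta$. So Lemma \ref{tail} gives $\bE S(y)_+^2\leq C\Delta^2$, and Cauchy--Schwarz gives $\bE S(y)_+\leq C\epsilon\Delta$. Finally $g(y)\leq\phi(y)\leq C\epsilon\Delta$, so $1/2\leq\|y\|_\ell\leq\mu(y)/\ell+C\epsilon$. Hence $\mu(y)\geq\ell/4$.
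\end{proof}

\subsection{Strict Convexity}

\begin{proof}[Proof of Theorem \ref{A}]
(i) Suppose the shape has a flat piece. Take $x$ from Lemma \ref{fast} and $y$ from Lemma \ref{free}. The event in Lemma \ref{fast} depends only on edges within distance $C\ell$ of the origin, and $\mu(y)\geq\ell/4$. So for a large constant integer $r$, its translates by the multiples of $ry$ are independent. Put
\[ X=\min_{0\leq j<J}S(jry,\,jry+x). \]
Then $X\leq S(x)$ always, and $X\leq-c\Delta$ with probability at least $1-(1-c)^J$. Since $\bE S(x)_+^2\leq C\Delta^2$, we can fix a constant $J$ with $\bE X\leq-c\Delta/2$. None of $c,r,J$ depends on $\epsilon$.

For the minimizing $j$, travel from $0$ to $jry$ in steps of $y$, cross to $jry+x$, and continue in steps of $y$ to $Jry+x$. This shows that
\[ S(Jry+x)\leq X+\sum_{i=0}^{Jr-1}\Big[S\big(iy,(i+1)y\big)_++S\big(x+iy,x+(i+1)y\big)_+\Big]. \]
Taking expectations,
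\[ 0\leq\phi(Jry+x)\leq-c\Delta/2+2JrC\epsilon\Delta. \]
The right side is negative for small $\epsilon$, a contradiction.

(ii) Apply Lemma \ref{pieces} with two pieces, together with $T(0,z)/\mu(z)\to1$. Almost surely, uniformly over vertices $u$ of the geodesic from $0$ to $z$,
\[ \mu(u)+\mu(z-u)\leq(1+o(1))\mu(z). \]
By (i), the equality $\mu(u)+\mu(z-u)=\mu(z)$ holds only for $u\in[0,z]$. Rescaling by $\mu(z)$ and using compactness gives the claim.
\end{proof}

\section{Extensions and Open Questions}

Theorem \ref{A} does not cover every continuous law. Apart from boundedness of the density and moment bounds, we used log-concavity for the exchange of heights in Lemma \ref{exch}, for the density and tail bounds, and for the coupling in Lemma \ref{semi}. The first of these seems the hardest to replace. The strict convexity conjecture remains open outside the log-concave class.

The proof is also qualitative: it gives no modulus of convexity, and it says nothing about corners. We end with two questions. Does the boundary of the shape separate from each supporting hyperplane at least like a power of the distance? And does Theorem \ref{C} hold with $\liminf$ in place of $\limsup$?

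\end{document}
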